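# Hitchin surface subgroups in all lattices of higher-rank split simple Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every lattice, uniform or not, in a split real simple Lie group of rank at least two contains a Zariski-dense Hitchin surface subgroup. In particular, every lattice in $\mathrm{SL}_3(\mathbb R)$ contains a closed surface group, and $\mathrm{SL}_n(\mathbb Z)$ contains a Hitchin surface group for every $n\ge3$.

## 1. Introduction

Throughout, $\mathbf G$ is a split semisimple adjoint group over $\mathbb R$ of rank $r\ge2$, and $G=\mathbf G(\mathbb R)^\circ$. We fix a lattice $\Gamma<G$ that is uniform or irreducible. If $G$ is simple, for example $\mathrm{PSL}_n(\mathbb R)$ with $n\ge 3$, then $\Gamma$ is an arbitrary lattice.

Let $\Sigma$ be a closed oriented surface of genus at least two. A representation $\pi_1\Sigma\to G$ is *Hitchin* if, up to conjugation in $\mathbf G(\mathbb R)$, it can be deformed to a Fuchsian representation into the principal $\mathrm{PSL}_2(\mathbb R)$. Hitchin representations are discrete and faithful [La, FG]. We call their images *Hitchin subgroups*.

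**Theorem A.** *The lattice $\Gamma$ contains a Zariski-dense Hitchin subgroup. For some genus, it contains infinitely many such subgroups of that genus that are pairwise non-conjugate in $G$.*

Passing to torsion-free subgroups of finite index removes finite centres, so we obtain the following.

**Corollary B.**

1. *Every lattice in $\mathrm{SL}_3(\mathbb R)$ contains a closed surface group of genus at least two.*
2. *Every lattice in $\mathrm{PSL}_n(\mathbb R)$, $n\geq 3$, contains a Hitchin subgroup.*
3. *The groups $\mathrm{SL}_n(\mathbb Z)$, $n\ge3$, and $\mathrm{Sp}_{2n}(\mathbb Z)$, $n\ge2$, contain Zariski-dense Hitchin subgroups.*

### Previous results

Kahn and Marković [KM1] constructed surface subgroups in all uniform lattices of $\mathrm{PSL}_2(\mathbb C)$. Hamenstädt [Ha] and Kahn–Rao [KR] treated the other groups of rank one. Kahn, Labourie and Mozes [KLM] treated uniform lattices in groups satisfying a *flip assumption*. That assumption fails for split real groups.

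For split groups, Hitchin subgroups were known in particular families of lattices. They exist in $\mathrm{SL}_n(\mathbb Z)$ for $n=4$ and for odd $n$, by work of Kac–Vinberg, Long–Reid–Thistlethwaite [LRT] and Long–Thistlethwaite [LT]. Audibert [A1, A2] found them in many further lattices. These include:

- all non-uniform lattices of $\mathrm{SL}_p(\mathbb R)$, for $p$ an odd prime;
- all uniform lattices of $\mathrm{Sp}_{2n}(\mathbb R)$, of $G_2$, and of $\mathrm{SO}(k+1,k)$ for $k\equiv1,2 \pmod 4$;
- infinitely many commensurability classes of uniform lattices in each $\mathrm{SL}_n(\mathbb R)$.

Audibert, Douba, Lee and Marquis [ADLM] found Zariski-dense surface subgroups in every $\mathrm{SL}_n(\mathbb Z)$, $n\ge3$, but these are not Hitchin for $n\ge4$.

Most recently, [G2] constructs non-Hitchin surface subgroups of genus two in every uniform lattice of $\mathrm{PSL}_n(\mathbb R)$ for $n>3$. Question 1.2 of that paper asks whether every uniform lattice of $\mathrm{SL}_3(\mathbb R)$ contains a surface subgroup, and whether every uniform lattice of $\mathrm{PSL}_n(\mathbb R)$ contains a Hitchin subgroup. Theorem A answers both questions. It also covers non-uniform lattices and all split types. It gives no bound on the genus.

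### Method

Our setup resembles the one used by Hillen [Hi], following Long and Reid [LR]. One works in a family of representations that are *all* discrete and faithful, so that the only task is to make the image lie in a lattice. In [Hi] the family is a curve of convex projective structures, and its integral points come from Pell's equation.

Our family consists of the Hitchin representations of all genera. For $\mathrm{SL}_3(\mathbb R)$ these are again convex projective structures. Because faithfulness is automatic, we may glue pairs of pants of arbitrary shape with arbitrary twists. Landing in $\Gamma$ then becomes a system of linear equations in non-negative integers.

If this system had no solution, duality would give a non-trivial "area" functional on pants. We show that such a functional grows polynomially (§6), tends to zero on long random pants (§7), and therefore vanishes on all pants (§8). Once one surface is found, the units of a torus take the place of the Pell solutions and give infinitely many.

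Gluing equidistributed pants and correcting the error homologically are ideas of Kahn and Marković [KM1, KM2]. The cone of boundaries is in the spirit of Calegari [C]. The random detours of §6 are inspired by the random flats of Leuzinger and Young [LY].

## 2. Positivity

Fix a pinning of $\mathbf G$, with split torus $T$, simple roots $\chi_i$, opposite unipotent groups $U,U^-$, and simple root subgroups $u_i(t)\subset U$. Put
$$A=T(\mathbb R)^\circ,\qquad A^+=\{a\in A:\chi_i(a)>1\text{ for all }i\}.$$
For a reduced word $(i_1,\dots,i_\ell)$ of the longest Weyl element, let
$$U_+=\{u_{i_1}(t_1)\cdots u_{i_\ell}(t_\ell):t_1,\dots,t_\ell>0\}.$$
Define $U_+^-\subset U^-$ similarly, and put $S=U_+AU_+^-$. For $\mathrm{PSL}_n(\mathbb R)$, this is the set of totally positive matrices. Let $\infty$ and $0$ be the full flags fixed by $U$ and $U^-$, and put $D=U_+0$.

We use the following results of Lusztig [Lu].

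- **(L1)** The parametrization of $U_+$ is a diffeomorphism onto an open subset of $U$. The set $U_+$ is stable under conjugation by $A$, and under multiplication on either side by the monoid $U_{\ge0}$ generated by the $u_i(t)$, $t\ge0$. The set $S$ is an open contractible semigroup.
- **(L2)** We have $D=U^-_+\infty$, and $D$ is a connected component of the set of flags transverse to both $0$ and $\infty$. Every $s\in S$ maps the closure $\operatorname{cl}D$ into $D$.
- **(L3)** Every $s\in S$ is conjugate in $G$ to an element of $A^+$. Its attracting flag lies in $D$.

Let $\phi:\mathrm{PSL}_2(\mathbb R)\to G$ be the principal homomorphism of the pinning. It sends $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ into $U_+$ for $t>0$, and matrices with positive entries into $S$. We identify $\mathbb{RP}^1$ with the $\phi$-orbit of the flag $0$. Put
$$\sigma=\phi\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad \bar g=\sigma g^{-1}\sigma,\qquad [p,q]=\sigma p^{-1}q .$$
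Then $\sigma^2=1$ and $\overline{[p,q]}=[q,p]$. The map $g\mapsto\bar g$ exchanges $U_+$ and $U_+^-$, and preserves $S$.

Let $\theta$ be the pinned automorphism given by the opposition involution. It fixes the image of $\phi$, preserves $U_+$ and $S$, and satisfies $\theta(a)=\bar a$ on $A$.

For $n,n'\in U$, write $n0<n'0$ if $n^{-1}n'\in U_+$. This partial order is invariant under $AU$. We have $D=\{\xi>0\}$ and $\sigma D=\{\xi<0\}$. A tuple of flags is *positive* if some $\mathbf G(\mathbb R)$-translate of it has the form $(\infty,\xi_1,\dots,\xi_k)$ with $\xi_1<\dots<\xi_k$. We use three standard facts [FG, GLW].

- **(P1)** Positivity is an open condition. It is preserved by $\theta$, by dihedral permutations and by passing to subtuples. The flags of a positive tuple are pairwise transverse.
- **(P2)** If $(\infty,\xi_1,\dots,\xi_k)$ is positive and $\xi_i<\xi_j$ for one pair $i<j$, then $\xi_1<\dots<\xi_k$.
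- **(P3)** A representation of $\pi_1\Sigma$ is Hitchin if it admits an equivariant map, from a non-empty invariant subset of $\partial\pi_1\Sigma$ to the flag manifold, that sends cyclically ordered tuples to positive tuples. Such representations are Borel Anosov. (See [FG, Theorem 1.15] and [GLW, Theorem A].)

**Definition.** A *polygon* is a cyclically ordered tuple $(p_1,\dots,p_k)$ in $G$, with $k\ge2$, such that
$$(p_10,\ p_11,\ p_1\infty,\ \dots,\ p_k0,\ p_k1,\ p_k\infty)$$
is positive. A polygon with $k=3$ is a *tripod*.

In $\mathrm{PSL}_2(\mathbb R)$ the condition says that the intervals $p_j[0,\infty]$ are disjoint and in cyclic order. Left translates, $\theta$-images and subtuples of polygons are polygons.

**Lemma 2.1.**

1. *$(p,q)$ is a polygon if and only if $[p,q]\in S$.*
2. *If $(p_1,\dots,p_k,x)$ and $(x\sigma,q_1,\dots,q_l)$ are polygons, so is $(p_1,\dots,p_k,q_1,\dots,q_l)$. In particular, an entry $p$ of a polygon may be replaced by $ps$ for any $s\in S$.*
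3. *A new entry can be inserted between any two consecutive entries of a polygon.*
4. *The set of tripods is open and connected.*

*Proof.* (1) Translate so that $p=\sigma$. By (P2), the condition is $0<q0<q1<q\infty$. By (L2), the inequalities $0<q0<q\infty$ say that $q=nyt$ with $n\in U_+$, $y\in U_+^-$ and $t\in T(\mathbb R)$. The remaining condition is that $(\infty,0,yt1,y\infty)$ be positive, or equivalently that $(\infty,y^{-1}\infty,0,t1)$ be positive. As $y^{-1}\infty<0$, this means $t1\in D$, that is, $t\in A$.

(2) Translate so that $x=1$. By (P2), the flags of the $p_j$ are increasing and $<0$, and those of the $q_j$ are increasing and $>0$.

(3) Translate so that the two entries are $\sigma$ and $q$. Insert $\phi(g)$, where $g[0,\infty]\subset(0,\epsilon)$ and $\epsilon$ is small.

(4) Openness follows from (P1). By (1), the tripods with first entry $\sigma$ are the triples $(\sigma,s,ns')$ with $s,s'\in S$, where $n\in U$ is defined by $n0=s\infty$. So the set of tripods is homeomorphic to $G\times S\times S$. ∎

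## 3. Cuffs, pants and gluing

Let $X=\Gamma\backslash G$. A *cuff* is a pair $(\mathcal O,\lambda)$, where $\mathcal O\subset X$ is an $A$-orbit and $\lambda\in A^+$ fixes its points. Equivalently, it is a $\Gamma$-conjugacy class of pairs $(\gamma,kA)$ with $\gamma\in\Gamma$ and $k^{-1}\gamma k\in A^+$. Its *reverse* is $(\mathcal O\sigma,\theta(\lambda))$, which corresponds to $(\gamma^{-1},k\sigma A)$.

Let $W$ be the real vector space generated by the cuffs, subject to the relations that a cuff and its reverse sum to zero.

The map $G/A\times A^+\to G$, $(kA,\lambda)\mapsto k\lambda k^{-1}$, is a finite covering of its image. By (L1) and (L3), we can therefore write
$$g=\kappa(g)\lambda(g)\kappa(g)^{-1}\qquad(g\in S)$$
with $\kappa(g)A$ and $\lambda(g)\in A^+$ continuous in $g$. We normalize by requiring $\kappa(g)\in\phi(\mathrm{PSL}_2(\mathbb R))A$ when $g$ is the $\phi$-image of a positive matrix. We choose the representative $\kappa(g)\in G$ by a fixed continuous section of $G\to G/A$. Then
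$$\kappa(ss')A=s\,\kappa(s's)A,\qquad \kappa(\bar g)A=\sigma\kappa(g)\sigma A\qquad(s,s',g\in S).$$
Indeed, in each identity the two sides are continuous lifts of the same map, and they agree on $\phi$-images of positive matrices.

A *loop* is a pair $(x,g)\in X\times S$ with $xg=x$. Its cuff is $\langle x;g\rangle=(x\kappa(g)A,\lambda(g))$. The identities above give
$$\langle x;ss'\rangle=\langle xs;s's\rangle,\qquad \langle x\sigma;\bar g\rangle=-\langle x;g\rangle. \tag{3.1}$$
For $\gamma\in\Gamma\cap S$ we write $\langle\gamma\rangle=\langle\Gamma;\gamma\rangle$.

A *bigon* is a quadruple $(p,p',q,q')$ in $G$ with
$$[p,p'],\,[q',q]\in S,\qquad \Gamma q=\Gamma p\sigma,\qquad \Gamma q'=\Gamma p'\sigma .$$
Its cuff is $\langle\Gamma p';[q',q][p,p']\rangle$. By (3.1), the bigon $(p',p,q',q)$ has the reverse cuff.

A *pair of pants* $P$ consists of two tripods $(p_1,p_2,p_3)$ and $(q_3,q_2,q_1)$ such that each $\gamma_i=p_i\sigma q_i^{-1}$ lies in $\Gamma$. Its *boundary* $\partial P\in W$ is the sum of the cuffs of the three bigons $(p_i,p_{i+1},q_i,q_{i+1})$, $i\in\mathbb Z/3$.

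The underlying surface of $P$ is the thickening of the planar graph with two vertices joined by three edges. Its holonomy sends the path that goes out along edge $j$ and back along edge $i$ to $\gamma_j\gamma_i^{-1}$. The three cuffs correspond to the boundary elements $\gamma_{i+1}\gamma_i^{-1}$.

**Proposition 3.1.** *Suppose that the cuffs of finitely many pants are matched in pairs, each with its reverse. Glue the pants accordingly. For each matched pair, use any element of $\Gamma$ that carries one representative $(\gamma',k'A)$ to the reverse $(\gamma^{-1},k\sigma A)$ of the other. Then, on each component $\Sigma$ of the resulting closed oriented surface, the holonomy $\pi_1\Sigma\to\Gamma$ is Hitchin.*

*Proof.* First consider one pair of pants. The universal cover of its graph is a planar trivalent tree. The two tripods assign equivariantly an element $p(e)\in G$ to each oriented edge $e$. Reversing $e$ multiplies $p(e)$ on the right by $\sigma$, and the edges leaving a vertex give a tripod. By Lemma 2.1(2), the edges leaving any finite subtree give a polygon.

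To each end of a boundary line of the thickened tree, assign the attracting flag of the boundary element $\gamma$ that translates towards it. If $e$ lies on that line and points towards that end, then $p(e)^{-1}\gamma p(e)\in S$. So the flag lies in $p(e)D$.

Finitely many distinct ends leave a large subtree through distinct edges of this kind. By (P2), we may replace each flag $p(e)1$ of the resulting polygon by any flag of $p(e)D$ without losing positivity. Thus our assignment of flags is positive.

Next let $(\gamma,kA)$ represent one of the three cuffs. Its boundary line has flags $k\infty$ and $k0$. We claim that every other assigned flag $\xi$ lies in $k\sigma D$.

The construction so far makes sense for any two tripods, with holonomy in $G$. The flag $\xi$ and the coset $kA$ vary continuously with the tripods, and $\xi$ remains transverse to $k0$ and $k\infty$. By (L2) and Lemma 2.1(4), it suffices to check the claim for tripods in $\mathrm{PSL}_2(\mathbb R)$. There, the boundary line takes at each vertex the edge that immediately follows the incoming edge in cyclic order. Hence all other ends lie on the arc from $k\infty$ to $k0$, which is $k(-\infty,0)$. This proves the claim.

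The universal cover of $\Sigma$ is a tree of universal covers of pants. Two adjacent pieces share flags $k0$ and $k\infty$. By the claim, their other flags lie in $k\sigma D$ and in $kD$, respectively.

Now add the pieces one at a time. At each step, translate by $k^{-1}$. By (P2), the old flags other than $0,\infty$ are increasing and $<0$, and the new ones are increasing and $>0$. So their union is positive. We obtain a positive equivariant map on the endpoints of all lifts of cuffs, and (P3) applies. ∎

Let $\mathcal C\subset W$ be the set of finite non-negative combinations of boundaries of pants. We write $v\le v'$ if $v'-v\in\mathcal C$.

## 4. Mixing

Let $|g|=d(o,go)$, where $o$ is a point of the symmetric space fixed by $\sigma$. For $x\in X$, let $|x|=\min\{|g|:x=\Gamma g\}$. Normalize Haar measure so that $X$ has volume one. The letters $C$ and $c_0$ denote positive constants that may change from line to line.

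We use the following facts. The first two are standard for uniform lattices. For non-uniform irreducible lattices, see [KlM, Theorem 1.12, Corollary 3.5 and §5].

- **(M1)** The representation $L^2_0(X)$ has no almost invariant vectors.
- **(M2)** $\operatorname{vol}\{x:|x|>t\}\le Ce^{-c_0t}$.
- **(M3)** If $\Gamma$ is non-uniform, the matrix coefficients of smooth vectors of $L_0^2(X)$ are at most $Ce^{-c_0|g|}$ times the product of their Sobolev norms of a fixed order.

Choose a non-empty $\theta$-invariant open set $O$ with compact closure in $S$. Choose a non-empty open set $O_0$ with closure in $O$. Let $\mu$ and $\mu_0$ be the uniform probability densities on these sets. For an integer $R\ge3$, put
$$\nu=\mu^{*R},\qquad \nu_0=\mu_0*\mu^{*(R-2)}*\mu_0 .$$
For a density $\psi$ on $G$ and $x,y\in X$, put $K_\psi(x,y)=\sum_{g:\,xg=y}\psi(g)$.

**Lemma 4.1.** *For $\psi\in\{\nu,\nu_0\}$,*
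$$|K_\psi(x,y)-1|\le Ce^{C|x|+C|y|-c_0R},\qquad \|K_\psi(x,\cdot)-1\|_2\le Ce^{C|x|-c_0R}.$$
*Consequently, for all $x,y\in X$ there is $s\in S$ with $xs=y$ and $|s|\le C(1+|x|+|y|)$.*

*Proof.* The function $K_\psi$ is the kernel of the averaging operator of $\psi$, and it has integral one in each variable. By (M1) and the connectedness of $G$, the operator of $\mu$ has norm less than one on $L^2_0(X)$ [BHV, Appendix G].

A ball of radius $t$ in $G$ contains at most $Ce^{Ct}$ points of $\Gamma$. Hence $K_\mu(x,y)$ and $K_{\mu_0}(x,y)$ are at most $Ce^{C\min(|x|,|y|)}$. Apply this bound to the outer convolution factors, and the spectral gap to the inner ones. This gives both estimates.

For the last assertion, take $R$ of order $1+|x|+|y|$, large enough that $K_\nu(x,y)>0$. ∎

By Lemmas 2.1 and 4.1, any entry $p$ of a polygon can be replaced by an element of $\Gamma\cap pS$, or by one of $\Gamma\sigma\cap pS$. In particular, we can insert elements of $\Gamma$ into any polygon.

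**Lemma 4.2.** *Suppose that $\Gamma$ is non-uniform. There are $k\in\mathbb N$ and $c_1>0$, depending only on $G$ and $\Gamma$, with the following property. Fix $\psi\in C_c^\infty(X)$ and compact sets $X_0\subset X$ and $U_0\subset U$. Then*
$$\int_U\varrho(z)\psi(xzh)\,dz=\int_U\varrho\int_X\psi+O\big(\|\varrho\|_{C^k}e^{-c_1|h|}\big),$$
*uniformly over $x\in X_0$, smooth $\varrho$ supported in $U_0$, and $h\in A$ with all $\chi_i(h)\le1$.*

*Proof.* This is Margulis's thickening argument. Extend $\varrho$ to the open set $U\cdot AU^-$ using a bump function of radius $\epsilon$ and integral one on $AU^-$. The map $p\mapsto h^{-1}ph$ does not expand $AU^-$, so the integral changes by $O(\epsilon\|\varrho\|_\infty)$. By (M3), the thickened integral is
$$\int\varrho\int\psi+O(\epsilon^{-C}\|\varrho\|_{C^k}e^{-c_0|h|}).$$
Take $\epsilon$ to be a small power of $e^{-|h|}$. ∎

## 5. Two inequalities

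Put $\mathcal P=\Gamma\cap\sigma S$ and $\mathcal Q=\Gamma\cap S\sigma$. Both sets are non-empty and closed under inversion. Moreover $\mathcal Q\mathcal P\subset S$ and $\mathcal Q\mathcal P\mathcal Q\subset\mathcal Q$. By (3.1),
$$\langle d^{-1}c^{-1}\rangle=-\langle dc\rangle\qquad(d\in\mathcal Q,\ c\in\mathcal P). \tag{5.1}$$

**Lemma 5.1.** *Let $(p_1,\dots,p_k)$ and $(p'_k,\dots,p'_1)$ be polygons in $\Gamma$, with $k\ge3$. Let $Y_1,\dots,Y_k\in\mathcal Q$, and put $c_j=p_j^{-1}p_{j+1}$ and $c_j'=(p'_{j+1})^{-1}p_j'$. Then*
$$\sum_{j\in\mathbb Z/k}\langle Y_{j+1}c_j'Y_j^{-1}c_j\rangle$$
*is the sum of the boundaries of $k-2$ pairs of pants.*

*Proof.* By (3.1), the $j$th term is the cuff of the bigon $(p_jY_j\sigma,\ p_{j+1}Y_{j+1}\sigma,\ p_j',\ p'_{j+1})$. This proves the case $k=3$. In general, triangulate both polygons using the index triples $(1,j,j+1)$. The terms on the diagonals cancel by (5.1). ∎

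**Lemma 5.2.** *Let $\zeta$ be the cuff of a bigon $(p,p',q,q')$. Let $a,b\in\Gamma$ be such that $(p,a,p')$ and $(q',b,q)$ are tripods. Put*
$$\alpha=b^{-1}q\sigma p^{-1}a,\qquad \beta=a^{-1}p'\sigma (q')^{-1}b .$$
*Then $\alpha,\beta\in\mathcal P$, and for all $Y_1,Y_2\in\mathcal Q$,*
$$2\zeta\le\langle Y_2\alpha Y_1^{-1}\alpha\rangle+\langle Y_1\beta Y_2^{-1}\beta\rangle .$$

*Proof.* The elements $\alpha$ and $\beta$ lie in $\Gamma$. Also $\sigma\alpha=[b,q][p,a]$ and $\sigma\beta=[a,p'][q',b]$ lie in $S$.

For $d\in\mathcal Q$, the tripods $(p,a,p')$ and $(q',bd^{-1}\sigma,q)$ form a pair of pants. By (3.1), its cuffs are $\langle d\alpha\rangle$, $\langle d^{-1}\beta\rangle$ and $-\zeta$. Take first $d=Y_2\alpha Y_1^{-1}$ and then $d=Y_1^{-1}\beta^{-1}Y_2$. This gives
$$\zeta\le\langle Y_2\alpha Y_1^{-1}\alpha\rangle+\langle Y_1\alpha^{-1}Y_2^{-1}\beta\rangle,$$
$$\zeta\le\langle Y_1^{-1}\beta^{-1}Y_2\alpha\rangle+\langle Y_2^{-1}\beta Y_1\beta\rangle .$$
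Add these inequalities. By (3.1) and (5.1), the two mixed terms cancel, and the last term equals $\langle Y_1\beta Y_2^{-1}\beta\rangle$. ∎

## 6. A polynomial bound

Fix $w\in\Gamma\cap S$ and put $\mathcal P_w=w^{-1}\mathcal Pw\subset\mathcal P$. The next lemma uses higher rank to keep a path out of the cusps.

**Lemma 6.1.** *There are $N$ and $R_0$ with the following property. Let $R\ge R_0$, and let $c\in\mathcal P_w$ satisfy $|c|\le R$. Then there is a polygon $(1=r_0,r_1,\dots,r_N=c)$ in $\Gamma$ whose steps $c_j=r_{j-1}^{-1}r_j$ satisfy:*

- *$|c_1|,|c_N|\le R_0$;*
- *$c_j\in\mathcal P_w$ and $|c_j|\le R/2$ for $1<j<N$.*

*Proof.* In this proof, "fixed" and "bounded" mean independently of $c$ and $R$.

**Step 1: two free parameters.** Write
$$\sigma c=\bar wsw=nay,\qquad s\in S,\quad n\in U_+,\quad a\in A,\quad y\in U_+^- .$$
Since $n0\in\bar w\operatorname{cl}D$, the element $n$ lies in a fixed compact subset of $U_+$. Applying the same argument to $\overline{\sigma c}$ shows that $y$ lies in a fixed compact set.

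Choose $u=\phi\left(\begin{smallmatrix}1&\epsilon\\0&1\end{smallmatrix}\right)$ with $\epsilon>0$, and a compact ball $\mathcal Z\subset U_+$. Take both so close to the identity that
$$(uz)^{-1}\bar w\in S,\qquad wy^{-1}(z'u)^{-1}y\in S$$
for all $z,z'\in\mathcal Z$ and all $y$ in that compact set. Define $m=m(z,z')\in U$ by
$$na=u\,z\,m\,a\,z'\,u. \tag{6.1}$$
Then
$$may=\big((uz)^{-1}\bar w\big)\,s\,\big(wy^{-1}(z'u)^{-1}y\big).$$
Apply this to the flag $0$. By (L2), $m$ lies in a fixed compact set $\mathcal M\subset U_+$.

By (6.1), the element $az'ua^{-1}$ is bounded. The simple root coordinates of $z'u$ are bounded below, so $\chi_i(a)\le C$ for all $i$. Also $|a|\le R+C$.

**Step 2: a path of scales.** We will choose a small $\delta\in(0,1)$ and a large $\Lambda>1$. Let $a_t\in A$ have all simple roots equal to $e^{-t}$. For $1\le l\le\ell$, let the *peak* $b_l\in A$ have $\chi_{i_l}(b_l)=e^{-\delta R}$ and all other simple roots equal to $e^{-\Lambda R}$. Consider the broken line in $A\cong\mathbb R^r$ with vertices
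$$a_{\delta R},\ a_{\Lambda R},\ b_1,\ a_{\Lambda R},\ b_2,\ \dots,\ b_\ell,\ a_{\Lambda R},\ aa_{\Lambda R},\ aa_{\delta R}.$$
Subdivide each segment into the same number of equal parts. We obtain points $h_1,\dots,h_J$ with $|h_j^{-1}h_{j+1}|\le\delta R$ for large $R$, where $J$ depends only on $G$, $\delta$ and $\Lambda$. For all $i$ and $j$ we have $\chi_i(h_j)\le Ce^{-\delta R}$.

For $t\in\mathbb R_{>0}^\ell$, put
$$n_j=\begin{cases}h_juh_j^{-1}\,u_{i_l}(t_l)&\text{if $j$ is the index of the $l$th peak},\\ h_juh_j^{-1}&\text{otherwise.}\end{cases}$$
As $R\to\infty$, all the elements $h_juh_j^{-1}$ tend uniformly to $1$. So the map $t\mapsto n_1\cdots n_J$ converges, in $C^1$ on compact sets, to the diffeomorphism of (L1). For large $R$ we can therefore solve
$$n_1\cdots n_J=m$$
by a continuous function $t=t(m)$ on $\mathcal M$, with values in a fixed compact subset of $\mathbb R^\ell_{>0}$.

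Put
$$g_0=1,\qquad g_j=uz\,n_1\cdots n_{j-1}h_j\quad(1\le j\le J),\qquad g_{J+1}=nau^{-1}.$$
The first and last increments $g_j^{-1}g_{j+1}$ are $uza_{\delta R}$ and $ua_{\delta R}^{-1}z'$. The others are $uh_j^{-1}h_{j+1}$ or, at a peak, $u\,u_{i_l}(e^{\delta R}t_l)h_j^{-1}h_{j+1}$. Thus
$$g_j^{-1}g_{j+1}\in u\,U_{\ge0}A,\qquad |g_j^{-1}g_{j+1}|\le C_G\,\delta R+O(1), \tag{6.2}$$
where $C_G$ depends only on $G$. Fix $\delta$ with $C_G\delta\le1/4$.

**Step 3: avoiding the cusps.** We claim that $z$ and $z'$ can be chosen so that all the points $\Gamma\sigma g_j$ lie in a fixed compact subset of $X$. This is automatic for $j=0$. It is also automatic for $j=J+1$, because $\Gamma\sigma g_{J+1}=\Gamma y^{-1}u^{-1}$. If $\Gamma$ is uniform there is nothing to prove, and we take $\Lambda=2$.

Otherwise, choose $z$ and $z'$ independently with a fixed smooth density supported in $\mathcal Z$. We show that, if $\Lambda$ is large enough, then
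$$\mathbb E\,\psi(\Gamma\sigma g_j)\longrightarrow\int_X\psi\qquad(R\to\infty) \tag{6.3}$$
for each $\psi\in C_c^\infty(X)$, uniformly in $c$ and in $1\le j\le J$. There are three cases.

*On the first segment,* $g_j=uzea_\tau$ with $\tau\ge\delta R$. Here $e=n_1\cdots n_{j-1}$ is bounded and independent of $z,z'$. Lemma 4.2 gives (6.3).

*On the last segment,* $h_j=aa_\tau$ with $\tau\ge\delta R$. By (6.1),
$$g_j=g_{J+1}(z')^{-1}ea_\tau,\qquad e=a^{-1}(n_j\cdots n_J)^{-1}a .$$
Again $e$ is bounded and independent of $z,z'$, and Lemma 4.2 applies.

*On the other segments,* some simple root of $h_j$ is at most $Ce^{-\Lambda R}$, because $r\ge2$. Hence $|h_j|\ge c_2\Lambda R-C$, where $c_2>0$ depends only on $G$.

Change variables from $(z,z')$ to $(z,m)$, using
$$z'=a^{-1}(m^{-1}z^{-1}u^{-1}n)a\,u^{-1}.$$
For fixed $z$, the Jacobian with respect to Haar measure is that of conjugation by $a^{-1}$ on $U$. Since $|a|\le R+C$, the joint density of $(z,m)$ has $C^k$-norm $O(e^{C_1R})$ in $z$, with $C_1$ independent of $\Lambda$.

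For fixed $m$, the product $n_1\cdots n_{j-1}$ is bounded and independent of $z$. Apply Lemma 4.2 in $z$, and integrate over $m\in\mathcal M$. The error is $O(e^{(C_1-c_1c_2\Lambda)R})$. Fixing $\Lambda>C_1/(c_1c_2)$ proves (6.3).

Now $J$ is fixed. Choose $\psi$ with $0\le\psi\le1$ and $\int\psi>1-1/(2J)$. For large $R$, the expectation of $\sum_{j=1}^J(1-\psi(\Gamma\sigma g_j))$ is less than one. So some choice of $z,z'$ puts all these points in the support of $\psi$. This proves the claim.

**Step 4: the polygon.** Fix $v=\phi(g)$ with $g[0,\infty]\subset(0,\epsilon)$. The three flags of $g_jv$ are increasing and lie strictly between $g_j0$ and $g_ju0$. Also $g_{J+1}u0=\sigma c0$. By (6.2) and (L1), the tuple $(\sigma,g_0v,\dots,g_{J+1}v,\sigma c)$ is a polygon.

Multiply it on the left by $\sigma$. By Step 3 and Lemma 4.1, there are bounded $s_j\in S$ with $\sigma g_jvs_j\in\Gamma$. Put
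$$r_{j+1}=\sigma g_jvs_jw\quad(0\le j\le J+1),\qquad N=J+3 .$$
The first and last steps are bounded. The others lie in $\mathcal P_w$ and have length at most $R/4+O(1)$. Taking $R_0$ large completes the proof. ∎

**Proposition 6.2.** *There are a finite set $\mathcal E$ of cuffs and an exponent $B$ with the following properties.*

1. *If $\zeta$ is the cuff of a bigon, then $2\zeta$ is bounded above by a sum of elements of $\mathcal E$.*
2. *Let $E\subset S$ be compact, and let $(x,g)$ be a loop with $g\in EES$. Then $2\langle x;g\rangle$ is bounded above by a sum of at most $C_E(1+|x|+|g|)^B$ elements of $\mathcal E$.*

*Proof.* Fix $Y\in\mathcal Q$. For $c,c'\in\mathcal P$, write $\{c',c\}=\langle Yc'Y^{-1}c\rangle$. Let $\mathcal E$ consist of those $\{c',c\}$ with $|c|,|c'|\le R_0$.

Suppose that $c,c'\in\mathcal P_w$ have length at most $R$, where $R\ge R_0$. Apply Lemma 6.1 to both. Then apply Lemma 5.1 with $p_j=r_j$ and $p_j'=r'_{N-j}$ for $0\le j\le N$, and with all $Y_j=Y$. The term that closes the polygon is $\{(c')^{-1},c^{-1}\}=-\{c',c\}$. Therefore
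$$\{c',c\}\le\sum_{j=1}^N\{c'_{N+1-j},c_j\}.$$
The first and last terms lie in $\mathcal E$. The others satisfy the same hypothesis with $R/2$ in place of $R$. By iteration, $\{c',c\}$ is bounded above by a sum of $O(R^B)$ elements of $\mathcal E$, where $B=\log_2N$.

In Lemma 5.2 we may replace $a,b$ by $aw,bw$, so that $\alpha,\beta\in\mathcal P_w$. Then $2\zeta\le\{\alpha,\alpha\}+\{\beta,\beta\}$. This proves (1).

For (2), write $g=e_1e_2s$ with $e_1,e_2\in E$ and $s\in S$, and write $x=\Gamma p'$. Put
$$q'=p'\sigma,\qquad q=p'e_1,\qquad p=p'(e_2s)^{-1}\sigma .$$
This is a bigon with $[q',q]=e_1$, $[p,p']=e_2s$ and cuff $\langle x;g\rangle$.

By Lemma 2.1 and compactness, for each $e\in E$ there is a tripod $(\sigma,e^*,e)$ with $e^*$ in a fixed finite set. Then $(p,p\sigma e_2^*,p')$ and $(q',q'\sigma e_1^*,q)$ are tripods. Move their middle entries into $\Gamma$ by Lemma 4.1, and multiply them by $w$. The resulting $\alpha$ and $\beta$ have length at most $C_E(1+|x|+|g|)$, which proves (2). ∎

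## 7. Random pants

In this section $f:W\to\mathbb R$ is linear and non-negative on $\mathcal C$. Apply Proposition 6.2 to a loop and to its reverse. For compact $E\subset S$ we obtain
$$|f\langle x;g\rangle|\le C_{E,f}(1+|x|+|g|)^B\qquad\text{if }g,\bar g\in EES. \tag{7.1}$$

The following exact cancellation replaces the flip assumption. Let $\Omega\subset X$ be compact with $\Omega\sigma=\Omega$. For a bounded Borel function $m$ with compact support in $S$, put
$$\mathcal T(m)=\int_X\sum_{g:\,xg=x}m(g)\,\mathbf 1_\Omega(x\kappa(g))\,\langle x;g\rangle\,dx .$$
Both $x$ and $g$ range over compact sets. So only finitely many cuffs occur, and $\mathcal T(m)\in W$.

**Lemma 7.1.** $\mathcal T(m)+\mathcal T(m\circ\theta)=0$.

*Proof.* Fix a cuff $(\mathcal O,\lambda)$ with $\mathcal O=\Gamma kA$, and let $\Delta=A\cap k^{-1}\Gamma k$. The loops with this cuff are the pairs $(\Gamma ky,y^{-1}\lambda y)$ with $y\in\Delta\backslash\mathcal Y$, where
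$$\mathcal Y=\{y\in G: y^{-1}\lambda y\in S,\ \ y\,\kappa(y^{-1}\lambda y)\in A\}.$$
The set $\mathcal Y$ is invariant under left multiplication by $A$. The quotient $A\backslash\mathcal Y$ maps bijectively onto the set of $y\in Z_G(A)\backslash G$ with $y^{-1}\lambda y\in S$.

Integrate first over $\Delta\backslash A$. We find that the weight of this cuff in $\mathcal T(m)$ is
$$\int_{\Delta\backslash A}\mathbf 1_\Omega(\Gamma ka)\,da\ \cdot\int_{Z_G(A)\backslash G}m(y^{-1}\lambda y)\,dy .$$
The first factor is unchanged when $\mathcal O$ is replaced by $\mathcal O\sigma$. The second is unchanged when $(\lambda,m)$ is replaced by $(\theta(\lambda),m\circ\theta)$, by the substitution $y\mapsto\theta(y)$. So the reverse cuff has the same weight in $\mathcal T(m\circ\theta)$. ∎

Let $Y_1,Y_2,Y_3$ be independent random elements of $\mathcal Q$, each taking the value $Y$ with probability proportional to $\nu_0(Y\sigma)$. This law has finite support. Its normalizing constant $K_{\nu_0}(\Gamma,\Gamma\sigma)$ tends to $1$ as $R\to\infty$. For $c,c'\in\mathcal P$, put
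$$H_R(c',c)=\mathbb E\,f\langle Y_2c'Y_1^{-1}c\rangle .$$
By (5.1),
$$H_R((c')^{-1},c^{-1})=-H_R(c',c). \tag{7.2}$$

**Proposition 7.2.** *For any two fixed polygons as in Lemma 5.1,*
$$\sum_{j\in\mathbb Z/k}H_R(c_j',c_j)\longrightarrow0\qquad(R\to\infty).$$

*Proof.* By triangulation and (7.2), we may assume that $k=3$.

**Step 1: moving the tripods through $X$.** Let $\Omega=\{x:|x|\le\varepsilon R\}$. Choose $\varepsilon>0$ so small that the errors in Lemma 4.1 are exponentially small in $R$ when $|x|,|y|\le\varepsilon R+O(1)$.

Suppose that $x,y\in X$ and $Z_1,Z_2,Z_3\in S$ satisfy
$$xp_iZ_i=yp_i'\sigma\qquad(i=1,2,3). \tag{7.3}$$
For lifts $\tilde x,\tilde y\in G$, the elements $\tilde xp_iZ_i$ and $\tilde yp_i'$ form a pair of pants $P$. By (3.1), its cuffs are $\langle xp_{i+1};g_i\rangle$, where
$$g_i=Z_{i+1}[p'_{i+1},p_i']\,\bar Z_i\,[p_i,p_{i+1}].$$
Summing over the solutions of (7.3), define
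$$I_R=\int_{\Omega\times\Omega}\sum_{Z_1,Z_2,Z_3}\nu(Z_1)\nu(Z_2)\nu(Z_3)\,f(\partial P)\,dx\,dy\ \ge0 .$$
This definition makes sense for any two tripods in $G$. Let $m_i$ be the density of $g_i$ when $Z_i$ and $Z_{i+1}$ are independent with density $\nu$. We claim that
$$I_R=f\big(\mathcal T(m_1+m_2+m_3)\big)+o(1). \tag{7.4}$$

There is a compact $E\subset S$, independent of $R$, such that $g_i,\bar g_i\in EES$. This has two consequences.

First, by (7.1), $f\langle xp_{i+1};g_i\rangle=O(R^B)$ when $|x|\le\varepsilon R+O(1)$.

Second, the attracting and repelling flags of $g_i$ lie in the compact sets $E\operatorname{cl}D\subset D$ and $\sigma E\operatorname{cl}D\subset\sigma D$. Every flag of $D$ is transverse to every flag of $\sigma D$. The space of transverse pairs is $G/Z_G(A)$, and $A$ has finite index in $Z_G(A)$. Hence $\kappa(g_i)$ is bounded independently of $R$.

Consider the contribution of the $i$th cuff to $I_R$. The sum over $Z_{i+2}$ is a value of $K_\nu$, exponentially close to $1$. We may replace it by $1$, at a cost $o(1)$.

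What remains is the integral of $\mathbf 1_\Omega(x)\mathbf 1_\Omega(y)f\langle xp_{i+1};g_i\rangle$ against a measure on quadruples $(x,y,Z_i,Z_{i+1})$. The $(x,y)$-marginal of this measure has density
$$K_\nu(xp_i,yp_i'\sigma)\,K_\nu(xp_{i+1},yp_{i+1}'\sigma).$$
When $|x|\le\varepsilon R+O(1)$, this density is exponentially close to $1$ in $L^1(dy)$, by Lemma 4.1.

Now replace the cutoff $\mathbf 1_\Omega(x)\mathbf 1_\Omega(y)$ by $\mathbf 1_\Omega(xp_{i+1}\kappa(g_i))$. The two cutoffs differ only where $|x|\le\varepsilon R+O(1)$ and, in addition, either $|x|\ge\varepsilon R-O(1)$ or $y\notin\Omega$. By (M2), this set has exponentially small measure. So the replacement also costs $o(1)$.

Finally, fix $x$. Integrating over $y$ and summing over $Z_{i+1}$ amounts to integrating $Z_{i+1}$ over $G$. The remaining condition in (7.3) says that $g_i$ fixes $xp_{i+1}$. After the substitution $x\mapsto xp_{i+1}$, the expression is exactly $f(\mathcal T(m_i))$. This proves (7.4).

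Apply (7.4) also to the $\theta$-images of the two tripods, and call the resulting integral $I_R^\theta$. This replaces each $m_i$ by $m_i\circ\theta$. By Lemma 7.1, $I_R+I_R^\theta\to0$. Both terms are non-negative, so $I_R\to0$.

**Step 2: returning to the given tripods.** Let $\mathcal B$ be a small ball about $1\in G$, independent of $R$, that injects into $X$. For $\tilde x,\tilde y\in\mathcal B$ and values $Y_i$ of our random variables, put
$$Z_i=(p_i^{-1}\tilde x^{-1}p_i)\,Y_i\,\big((p_i')^{-1}\tilde yp_i'\big)\sigma .$$
These elements satisfy (7.3), because $p_i,p_i',Y_i\in\Gamma$.

Each $Z_i$ is obtained from $Y_i\sigma$ by small left and right translations. Small translates of $O_0$ lie in $O$. So, if $\mathcal B$ is small enough, then $Z_i\in S$ and $\nu(Z_i)\ge c_0\nu_0(Y_i\sigma)$, with $c_0$ independent of $R$.

The corresponding pair of pants has $\gamma_i=p_iY_i(p_i')^{-1}$, independently of $\tilde x$ and $\tilde y$. A boundary element admits only finitely many cosets $kA$. By continuity, the cuffs are therefore the same as at $\tilde x=\tilde y=1$, where they are those of Lemma 5.1.

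The integrand of $I_R$ is non-negative, so we may keep only these terms. For large $R$ we obtain
$$0\le\sum_iH_R(c_i',c_i)\le C\,I_R\longrightarrow0 .\qquad∎$$

## 8. Closing up

**Proposition 8.1.** *A linear functional $f$ on $W$ that is non-negative on $\mathcal C$ vanishes on $\mathcal C$.*

*Proof.* Let $P$ be a pair of pants, with $p_i,q_i,\gamma_i$ as in §3. Insert elements $a_i,b_i\in\Gamma$ into its tripods to obtain polygons
$$(p_1,a_1,p_2,a_2,p_3,a_3),\qquad(q_3,b_2,q_2,b_1,q_1,b_3).$$
Put $\alpha_i=b_i^{-1}\gamma_i^{-1}a_i$ and $\beta_i=a_i^{-1}\gamma_{i+1}b_i$. Apply Lemma 5.2 to each cuff, and take expectations. This gives
$$2f(\partial P)\le\sum_i\big(H_R(\alpha_i,\alpha_i)+H_R(\beta_i,\beta_i)\big). \tag{8.1}$$
We show that the right side tends to zero.

Put $s_i=a_{i-1}^{-1}a_i$ and $t_i=b_i^{-1}b_{i-1}$. Apply Proposition 7.2 to the tripods $(a_1,a_2,a_3)$ and $(b_3,b_2,b_1)$, in both orders:
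$$\sum_iH_R(t_i,s_i)\to0,\qquad\sum_iH_R(s_i,t_i)\to0. \tag{8.2}$$

Since $\gamma_iq_i=p_i\sigma$, Lemma 2.1(2) shows that $(a_i,a_{i-1},\gamma_ib_{i-1},\gamma_ib_i)$ is a polygon. Its steps are $s_i^{-1},\beta_{i-1},t_i^{-1},\alpha_i$. Apply Proposition 7.2 with this polygon in both roles, so that $p'_j$ is its $(5-j)$th entry:
$$H_R(t_i^{-1},s_i^{-1})+H_R(\beta_{i-1},\beta_{i-1})+H_R(s_i^{-1},t_i^{-1})+H_R(\alpha_i,\alpha_i)\to0 .$$
Sum over $i$, and use (7.2) and (8.2). The right side of (8.1) tends to zero. Hence $f(\partial P)=0$. ∎

**Theorem 8.2.** *Every pair of pants $P$ is part of a closed surface, glued as in Proposition 3.1, with Hitchin holonomy in $\Gamma$.*

*Proof.* Let $V$ be the linear span of $\mathcal C$, and let $W_0$ be the span of the finite set $\mathcal E$. Choose finitely many pants $P_1=P,P_2,\dots,P_k$ whose boundaries span a space containing $V\cap W_0$. Put $\omega=\sum_j\partial P_j$.

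Every $v\in V$ is a non-negative combination of cuffs of bigons. By Proposition 6.2(1), $v\le v_0$ for some $v_0\in W_0$. Then $v_0\in V\cap W_0$, so $v_0\le t\omega$ for large $t$. Applying this to $-v$ shows that $V=\mathbb R\omega+\mathcal C$.

Suppose that $-\omega\notin\mathcal C$. Then the functional $t\omega\mapsto t$ is well defined and non-negative on $\mathbb R\omega\cap\mathcal C$. Since $V=\mathbb R\omega+\mathcal C$, the M. Riesz extension theorem extends it to a functional on $V$ that is non-negative on $\mathcal C$. Any further linear extension to $W$ contradicts Proposition 8.1.

Hence $\omega+\sum_lt_l\,\partial Q_l=0$ for finitely many pants $Q_l$ and real numbers $t_l\ge0$. This is a finite linear system with integer coefficients, so it also has a non-negative rational solution.

Clear denominators. Then double all multiplicities, in case some cuff is its own reverse. We obtain a finite collection of pants, including $P$, whose cuffs can be matched with their reverses. Apply Proposition 3.1 to the component containing $P$. ∎

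### Proof of Theorem A

**Zariski density.** By Lemma 4.1, the open sets $\gamma S$, $\gamma\in\Gamma$, cover $G$. By the same lemma, if two of them meet, then they share a point of $\Gamma$. Since $G$ is connected, $\Gamma\cap S$ generates $\Gamma$. The Zariski closure of a semigroup is a group, so $\Gamma\cap S$ is Zariski dense by Borel's density theorem.

Choose a pair of pants with $p_i\in\Gamma$ and $q_i\in\Gamma\sigma$. Replace $p_2,p_3$ by $p_2s,p_3s'$, with $s,s'\in\Gamma\cap S$. The generators $(g,h)=(\gamma_2\gamma_1^{-1},\gamma_3\gamma_1^{-1})$ of its holonomy group then range over a Zariski-dense subset of $G\times G$. We may therefore impose two non-empty Zariski-open conditions:

- (i) $\operatorname{Ad}g$ and $\operatorname{Ad}h$ generate the same associative algebra as $\operatorname{Ad}G$;
- (ii) the eigenvalue $1$ of $g$ on the exterior algebra of $\operatorname{Lie}G$ has the least possible multiplicity.

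By (i), the Lie algebra of the Zariski closure of the holonomy group is an ideal. The element $g$ is conjugate into $A^+$, so it has infinite order in every simple factor. Hence this ideal is all of $\operatorname{Lie}G$. Theorem 8.2 now gives a Zariski-dense Hitchin representation $\pi_1\Sigma\to\Gamma$.

**Infinitely many subgroups of one genus.** We bend by units, as in the work of Burger–Labourie–Wienhard (see [W]) and Audibert [A1, A2].

Let $(g,kA)$ be the first cuff of the chosen pants, and let $L\subset\Sigma$ be the corresponding curve. All eigenvalues of $\operatorname{Ad}g$ are positive, so (ii) says that $g$ is $\mathbb R$-hyper-regular in the sense of Prasad and Raghunathan. By [PR, Theorem 1.14], a lattice meets the centralizer of any of its $\mathbb R$-hyper-regular elements in a cocompact subgroup. Thus $\Delta=\Gamma\cap kAk^{-1}\cong\mathbb Z^r$.

Multiply the gluing element along $L$ by $\eta\in\Delta$. By Proposition 3.1, we obtain a Hitchin representation $\rho_\eta:\pi_1\Sigma\to\Gamma$. It is Zariski dense, since it still contains the chosen pants. A Dehn twist about $L$ changes $\eta$ to $\eta g^{\pm1}$.

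The centralizer of the holonomy of any pair of pants fixes a positive triple of flags, so it is trivial. It follows that distinct $\eta$ give non-conjugate representations.

Since $r\ge2$, the quotient $\Delta/g^{\mathbb Z}$ is infinite. Suppose that infinitely many $\eta_j$, distinct modulo $g^{\mathbb Z}$, gave conjugate images. Then $\rho_{\eta_j}$ is conjugate to $\rho\circ\psi_j$, for one Hitchin representation $\rho$ and mapping classes $\psi_j$, possibly orientation-reversing.

Take a finite set of curves consisting of $L$ and curves that fill $\Sigma\setminus L$. Their eigenvalues under $\rho_\eta$ do not depend on $\eta$. Since $\rho$ is Anosov, only finitely many conjugacy classes of $\pi_1\Sigma$ have given eigenvalues under $\rho$. So, along a subsequence, the $\psi_j$ agree on all these curves.

The stabilizer of this set of curves contains the group of Dehn twists about $L$ with finite index. Thus two of the $\psi_j$ differ by such a twist. The corresponding $\eta_j$ then agree modulo $g^{\mathbb Z}$, a contradiction. ∎
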